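\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathrm e}
\newcommand{\db}{\bar\partial}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\umdim}{\overline{\mathrm{mdim}}_M}
\newcommand{\urdim}{\overline{\mathrm{rdim}}}

\begin{document}

\title[Brody curves in K\"ahler manifolds]{Metric Mean Dimension of Brody Curves in K\"ahler Manifolds: Bend-and-Break and a Sharp Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

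\begin{abstract}
We prove that the space of Brody curves in a compact K\"ahler manifold has positive mean dimension if and only if the manifold contains a rational curve. Without rational curves, even the upper metric mean dimension vanishes (Theorem \ref{kahler}). Gromov conjectured the equivalence for projective manifolds, and it is known to fail for general compact complex manifolds. For a projective manifold of dimension $n$ we also prove a sharp inequality (Theorem \ref{sharp}): the dimension of a random Brody curve is at most $2(n+1)$ times its energy density, where the energy at a point is divided by the least degree of a rational curve through that point. In particular, ergodic random Brody curves of positive dimension lie in the uniruled locus. The main tool is a Monge--Amp\`ere estimate that counts approximate solutions of holomorphic equations, and takes the place of the complete family of curves in Mori's bend-and-break.
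\end{abstract}

\maketitle

\section{Introduction}

Mean dimension, defined by Gromov \cite{G99} and developed by Lindenstrauss and Weiss \cite{LW}, counts the parameters per unit volume of an infinite-dimensional dynamical system. It is bounded above by metric mean dimension \cite{LW}, which is a local quantity. Tsukamoto \cite{T22} showed for $\mathbb Z^k$ and $\mathbb R^k$, and He, Zhang and Zhang \cite{HZZ} for countable amenable groups, that metric mean dimension can be read from the $\varepsilon$-stable sets. The examples in \cite{HZZ} also show that the local estimates have to be uniform in the base point.

The geometric system behind this theory is the space $\M(X)$ of Brody curves, the $1$-Lipschitz holomorphic maps from $\C$ to a compact complex manifold $X$. For $X=\PP^N$ its mean dimension is $2(N+1)$ times the maximal energy density, by work of Matsuo and Tsukamoto \cite{MT,T18}. Tsukamoto \cite{T24} refined the upper bound to an inequality for each invariant measure.

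For other targets the first question is when the mean dimension is positive. Gromov \cite{G99} conjectured that, for projective $X$, this happens exactly when $X$ contains a rational curve; see \cite[Conjecture 6.1]{T09}. The difficulty is to produce the rational curve. Tsukamoto proved that the mean dimension vanishes when the Albanese map is an embedding \cite{T08}. He also found a non-K\"ahler threefold with no rational curve and positive mean dimension \cite[Proposition 6.2]{T09}.

\smallskip

In this paper we prove the conjectured equivalence for all compact K\"ahler manifolds, and a sharp quantitative form of it for projective manifolds.

\smallskip

Our model is the bend-and-break method of Mori and Miyaoka--Mori \cite{M,MM}: a complete family of maps from a compact curve, with enough values fixed, must release rational curves. Its optimal constant $n+1$ is due to Jovinelly, Lehmann and Riedl \cite{JLR}. Recent analytic constructions of rational curves \cite{DGX,LSWZ} start from curvature or from disc functionals. Here the only input is a large number of separated curves. They need not lie in an analytic family, their deformations may be obstructed, and their total energy is infinite.

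We localize near one curve and place its neighbours in a finite-dimensional space of approximate solutions. At a sparse set of marked points we then fix the value of the curve and the value of a potential for its energy. The K\"ahler condition makes the second constraint pluriharmonic. In the absence of rational curves, a sampling argument in the spirit of Beurling shows that the constrained space is relatively compact. Finally, a comparison of Monge--Amp\`ere masses shows that such a space has few separated points. The K\"ahler proof uses no projective embedding and no positivity of any bundle on $X$.

The sharp bound needs a second, algebraic, model in which curves are allowed to break. We do not know whether it holds for non-projective K\"ahler manifolds that contain rational curves.

\smallskip

Section \ref{state} states the results. Section \ref{preli} collects facts on covering numbers, Monge--Amp\`ere masses and bubbling. Section \ref{main} proves the counting estimate, Proposition \ref{key}, and then Theorem \ref{kahler}. Section \ref{proj} proves Theorem \ref{sharp} and its corollary.

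\section{Statements of main results}\label{state}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, with distance $d_X$. For a holomorphic map $f:\C\to X$ write $f^*\omega=|df|^2dxdy$. Let $\M(X)$ be the set of those $f$ with $|df|\le1$. It is compact for locally uniform convergence, and $\C$ acts on it by translation. A \emph{rational curve} is the image of a nonconstant holomorphic map $\PP^1\to X$.

Write $D(z,r)$ for an open disc and $D_R=D(0,R)$. For $\mathcal K\subset\M(X)$ and bounded $E\subset\C$, let $\#(\mathcal K,E,\varepsilon)$ be the least number of sets that cover $\mathcal K$ and have diameter at most $\varepsilon$ for $\sup_{z\in E}d_X(f(z),g(z))$. Put
\[
h_{\rm top}(\varepsilon)=\lim_{R\to\infty}\frac{\log\#(\M(X),D_R,\varepsilon)}{\pi R^2},\qquad
\umdim(\M(X))=\limsup_{\varepsilon\to0}\frac{h_{\rm top}(\varepsilon)}{\log\frac1\varepsilon}.
\]
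This is the upper metric mean dimension for the metric $\mathbf d(f,g)=\max_{[0,1]^2}d_X(f,g)$. We denote the topological mean dimension by $\mdim$.

\begin{theorem}\label{kahler}
For a compact K\"ahler manifold $X$ the following are equivalent:
\begin{enumerate}
\item $X$ contains a rational curve;
\item $\mdim(\M(X))>0$;
\item $\umdim(\M(X))>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By rescaling, the theorem remains true if the bound $|df|\le1$ is measured in any Hermitian metric on $X$. The existence of a K\"ahler metric cannot be dropped, by \cite[Proposition 6.2]{T09}.
\end{remark}

Now let $X\subset\PP^N$ be a projective manifold, with the Fubini--Study form normalized so that lines have area $1$. Let $a(x)\in\mathbb N\cup\{\infty\}$ be the least degree of a rational curve in $X$ through $x$. Put $a(X)=\min_xa(x)$, with the convention $1/\infty=0$, and
\[
\rho(X)=\lim_{R\to\infty}\ \sup_{f\in\M(X)}\frac1{\pi R^2}\int_{D_R}f^*\omega .
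\]
For an invariant probability measure $\mu$ on $\M(X)$, let $R(\mu,\varepsilon)$ be its rate distortion function for $\mathbf d$, as in \cite{T24}. Let $\urdim(\mu)=\limsup_{\varepsilon\to0}R(\mu,\varepsilon)/\log\frac1\varepsilon$.

\begin{theorem}\label{sharp}
Let $X\subset\PP^N$ be a projective manifold of dimension $n$. Then
\begin{equation}\label{s1}
\umdim(\M(X))\le\frac{2(n+1)\,\rho(X)}{a(X)},
\end{equation}
and every invariant probability measure $\mu$ on $\M(X)$ satisfies
\begin{equation}\label{s2}
\urdim(\mu)\le 2(n+1)\int\frac{|df|^2(0)}{a(f(0))}\,d\mu(f).
\end{equation}
\end{theorem}

\begin{remark}
For $X=\PP^n$ these are the upper bounds of \cite{T18} and \cite{T24}. In that case \eqref{s1} is an equality \cite{MT}, and many measures give equality in \eqref{s2} \cite{T24}. So the constant is optimal in every dimension.
\end{remark}

The second inequality locates the rational curves, as the Miyaoka--Mori theorem does.

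\begin{corollary}\label{degen}
Let $X\subset\PP^N$ be a projective manifold of dimension $n$, and let $\mu$ be ergodic with $\urdim(\mu)>0$. For $\mu$-almost every $f$, every point of $f(\C)$ lies on a rational curve of degree at most
\[
\frac{2(n+1)}{\urdim(\mu)}\int|dg|^2(0)\,d\mu(g).
\]
If $X$ is not uniruled, then almost every $f$ lies in one proper subvariety of $X$.
\end{corollary}

\section{Preliminaries}\label{preli}

We normalize $dd^c$ by $dd^c\log|z|=\delta_0$ on $\C$. The symbol $|S|$ denotes the cardinality of a finite set $S$.

\subsection{Covering numbers}\

We use the following standard facts; see \cite{T18} for (C1) and \cite{T24} for the definition behind (C4).

\begin{itemize}
\item[(C1)] By subadditivity, $h_{\rm top}(\varepsilon)\le\log\#(\M(X),Q,\varepsilon)/\operatorname{area}(Q)$ for every square $Q$. Also $\mdim\le\umdim$.
\item[(C2)] The holomorphic maps $D_2\to\C^l$ bounded by $t$ are covered by $\exp(C_l\log^2(2+t))$ sets of diameter at most $1$ on $D_1$. To see this, round off the first $O(\log(2+t))$ Taylor coefficients. Consequently $\log\#(\M(X),E,\tau)\le C_Xj\log^2(2/\tau)$ if $\tau\le1$ and $E$ is covered by $j$ unit discs.
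\item[(C3)] A ball of radius $\varepsilon$ in $\C^\nu$ for the root-mean-square norm is covered by $C^\nu$ balls of radius $\varepsilon$ for the maximum norm. Here $C$ is absolute, by comparison of volumes.
\item[(C4)] If $\mathcal P_L$ are finite Borel partitions of $\M(X)$ into sets of diameter less than $\varepsilon$ on $[0,L+1]^2$, then $R(\mu,\varepsilon)\le\limsup_LL^{-2}H_\mu(\mathcal P_L)$.
\end{itemize}

\subsection{Monge--Amp\`ere masses}\

Let $Y$ be a reduced complex space of pure dimension $m$. All plurisubharmonic (psh) functions below are continuous, and are locally restrictions of psh functions in a local embedding. They are finite unless stated otherwise. The following facts are in \cite{BT}, \cite{D85} and \cite[Chapter III]{D}.

\begin{itemize}
\item[(M1)] If $u=v$ outside a compact set, then $(dd^cu)^m$ and $(dd^cv)^m$ have the same total mass.
\item[(M2)] If $\{v<u\}$ is relatively compact, then $\int_{\{v<u\}}(dd^cu)^m\le\int_{\{v<u\}}(dd^cv)^m$.
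\item[(M3)] Let $\chi$ be psh with finitely many poles and with $\{\chi\le-t\}$ compact. Suppose $\chi(x)\le\log|x-y|+O(1)$ near some $y\in Y$. Then $\int_Y(dd^c\max(\chi,-t))^m\ge1$. This follows from the Lelong--Jensen formula and the comparison theorem for Lelong numbers.
\item[(M4)] Let $V\subset\C^\nu$ be an irreducible algebraic variety of dimension $m$. If $u_i$ are psh on $\C^\nu$ and $u_i\le d_i\log^+|x|+O(1)$, then $\int_Vdd^cu_1\wedge\dots\wedge dd^cu_m\le d_1\cdots d_m\deg V$.
\end{itemize}

We need a Chern--Levine--Nirenberg inequality with an explicit dependence on $m$.

\begin{lemma}\label{cln}
Let $B$ be the unit ball of any norm on $\C^m$, and let $u_i$ be psh on $B$ with $0\le u_i\le K_i$. Then $\int_{B/2}dd^cu_1\wedge\dots\wedge dd^cu_m\le4^mK_1\cdots K_m$.
\end{lemma}

\begin{proof}
The function $\max(u_i,4K_i\log(\|x\|/0.6))$ equals $u_i$ on $0.6B$, and equals its second argument for $\|x\|\ge0.9$. Extend it to $\C^m$ by that argument and apply (M4).
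\end{proof}

\subsection{Bubbling}\

If $X$ is compact K\"ahler and has no rational curve, Gromov's compactness theorem \cite{G85} gives for every $E$ a number $L(E)$ such that
\begin{equation}\label{nobubble}
g:D_1\to X\text{ holomorphic},\quad\int_{D_1}g^*\omega\le E\quad\Longrightarrow\quad|dg|(0)\le L(E).
\end{equation}

For $X\subset\PP^N$, let $\widehat X\subset\C^{N+1}$ be the affine cone. The sets $Z_j=\{x:a(x)\le j\}$ are Zariski closed \cite[II.2]{K}, so $1/a$ is upper semicontinuous.

\begin{lemma}\label{bubble}
Let holomorphic maps $G_j:D_1\to\widehat X\setminus\{0\}$ converge locally uniformly to a map $G$ with a zero of finite order $q\ge1$ at $0$. If $z_j\to0$ and $[G_j(z_j)]\to x$, then $a(x)\le q$.
\end{lemma}

\begin{proof}
We use induction on $q$. Choose coordinates in which every component of $G$ has order exactly $q$. Near $0$, each component of $G_j$ is a monic polynomial of degree $q$, with roots tending to $0$, times a unit that converges to a unit. Let $c_j$ be one of these roots and $r_j$ the diameter of the set of all of them. Then $r_j>0$, since $G_j$ has no zero.

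Along a subsequence, $r_j^{-q}G_j(c_j+r_j\zeta)$ converges to a polynomial map $P:\C\to\widehat X$ with components of degree $q$. Their roots form a set of diameter $1$, so every zero of $P$ has order less than $q$. We may assume that $(z_j-c_j)/r_j\to\zeta_\infty\in\PP^1$. If $\zeta_\infty$ is a zero of $P$, apply induction. Otherwise $x=[P](\zeta_\infty)$, and we are done if $[P]$ is nonconstant. If $[P]$ is constant, then $P$ has a zero. By a diagonal argument, $x$ is a limit of values of the rescaled maps at points tending to that zero, and induction applies again.
\end{proof}

\section{Proof of Theorem \ref{kahler}}\label{main}

\subsection{The counting estimate}\

In the next proposition, $\Psi$ represents equations that are satisfied to high precision. The function $p$ represents $k$ constraints that are satisfied only to a fixed precision. The conclusion is that only these $k$ constraints contribute a power of $1/\varepsilon$.

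\begin{prop}\label{key}
Let $Y$ be a reduced complex space of pure dimension $m$ whose compact analytic subsets are finite. Suppose that we are given:
\begin{itemize}
\item holomorphic maps $\Psi,\Phi$ from $Y$ to Banach spaces, with $\|\Phi\|\le K'$;
\item a holomorphic map $\Theta:Y\to\C^\nu$, with $\|\Theta\|_2\le K$ for some Hermitian norm;
\item a psh function $p:Y\to[-\infty,\infty)$ that is locally the pullback of a psh function by a holomorphic map to $\C^k$.
\end{itemize}
Assume that $\max(\log\|\Psi\|,p)$ is negative, and that its sublevel sets at negative levels are compact. Let $M\ge C_0(1+K^2\varepsilon^{-2}+\log(2+K'))$, where $C_0$ is an absolute constant. Let $S\subset Y$ be a finite set such that, for distinct $y,y'\in S$ in \emph{(a)} and for all $y\in S$ in \emph{(b)} and \emph{(c)},
\begin{enumerate}
\item[(a)] $\|\Theta(y)-\Theta(y')\|_2\ge\varepsilon$;
\item[(b)] $\|\Psi(y)\|\le\e^{-M}$;
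\item[(c)] $p\le-\frac14$ on the connected component of $y$ in $\{\|\Phi-\Phi(y)\|\le1\}$.
\end{enumerate}
Then, with $u_1=\max(\log\|\Psi\|,-1)$ and $u_2=\max(p,-1/M)$,
\begin{equation}\label{count}
|S|\le16^mM^k\max_{j\le\min(k,m)}\int_Y(dd^cu_1)^{m-j}\wedge(dd^cu_2)^j .
\end{equation}
\end{prop}

\begin{proof}
We first construct a psh function with a pole at each point of $S$. Choose a radial function $\theta\le0$ on $\C^\nu$, smooth off $0$, equal to $\log\|x\|_2$ for $\|x\|_2\le\frac14$ and to $0$ for $\|x\|_2\ge\frac12$. Then $\theta+C_1\|x\|_2^2$ is psh for a constant $C_1$ independent of $\nu$. By (a) the sets $O_y=\{\|\Theta-\Theta(y)\|_2<\varepsilon/2\}$ are disjoint, so
\[
\chi_0=\frac{C_1}{\varepsilon^2}\bigl(\|\Theta\|_2^2-K^2\bigr)-6+\sum_{y\in S}\theta\Bigl(\frac{\Theta-\Theta(y)}\varepsilon\Bigr)
\]
is psh. Put $A=C_1K^2\varepsilon^{-2}+7+\log(2+2K')$, and choose $C_0$ so that $M>4A+4$. Give $\Upsilon=(\Psi,\Phi)$ the maximum norm. Define
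\[
\chi=\max\bigl(\chi_0,\ \log\|\Upsilon-\Upsilon(y)\|-A\bigr)\ \text{ on }O_y,\qquad\chi=\chi_0\ \text{ elsewhere}.
\]
The second entry is smaller than $\chi_0$ near $\partial O_y$, so $\chi$ is psh. Moreover $\chi\le-6$, and $\chi>-A$ outside $\bigcup O_y$.

Set $\psi=\max(\log\|\Psi\|,Mp)$; its sublevel sets at negative levels are compact. Let $N_y\subset O_y$ be the component of $y$ in $\{\chi<-2A-\frac32\}$. On $N_y$ we have $\|\Upsilon-\Upsilon(y)\|\le\e^{-A-3/2}$. By (b) and (c), it follows that
\[
\|\Psi\|\le\e^{-A-3/2}+\e^{-M}<\e^{-A-1},\qquad Mp\le-M/4<-A-1\qquad\text{on }N_y .
\]
So $\psi<-A-1$ on $N_y$, and $N_y$ is relatively compact. The poles of $\chi$ in $N_y$ form a compact analytic set, hence a finite set. Also $\chi(x)\le\log|x-y|+O(1)$ near $y$. The function
\[
u=\max(\psi,\ \chi/2,\ -A-1)
\]
equals $\frac12\max(\chi,-2A-2)$ on $N_y$. By (M3), $(dd^cu)^m$ has mass at least $2^{-m}$ there. Next, $u$ agrees with $u_0=\max(\psi,-2)$ outside the compact set $\{\psi\le-2\}$. Hence (M1) gives
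\[
2^{-m}|S|\le\int_{\{\psi<-1\}}(dd^cu_0)^m .
\]

Finally let $v=4(u_1+Mu_2)+5$. On $\{\psi<-1\}$ we have $v=-3<u_0$. On $\{\psi>-\frac14\}$ we have $v>0>u_0$. By (M2) the last integral is at most $\int_Y(dd^cv)^m$. Expand this power. The terms containing $(dd^cu_2)^j$ with $j>k$ vanish, since $u_2$ depends locally on $k$ variables. This gives \eqref{count}.
\end{proof}

\subsection{A space of approximate solutions}\

Until the last paragraph of this section, $X$ contains no rational curve. Fix an integer $s\ge1$. The constants $C,c>0$ may change from line to line. They depend only on $X$ and $s$, and never on $R$, $\varepsilon$ or the curves involved.

Choose finitely many holomorphic charts $\tau_i$ carrying K\"ahler potentials $\varphi_i$, and a subordinate partition of unity $\rho_i$. For $d_X(x,y)<r_0$ put
\[
\Log_xy=\sum_i\rho_i(x)(d\tau_i)_x^{-1}\bigl(\tau_i(y)-\tau_i(x)\bigr)\in T_xX,\qquad\varphi_x(y)=\sum_i\rho_i(x)\varphi_i(y).
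\]
For small $r_0$, the map $\Log_x$ is a $2$-bi-Lipschitz holomorphic chart and $\varphi_x$ is a bounded K\"ahler potential. Both depend smoothly on $x$. Let $\Exp_x$ be the inverse chart, and let $P_{x,y}=(d_y\Log_x)^{-1}:T_xX\to T_yX$, which is holomorphic in $y$.

Let $R$ be a large multiple of $s$. Put $Q_t=[-t,t]^2$ and $Q=Q_R$, and let $\Sigma=\C/4R\,\mathbb Z[i]$. The \emph{marked points} $\Lambda\subset\Sigma$ are the centres of the squares of the grid $s\mathbb Z[i]$. The \emph{outer zone} is $O=\Sigma\setminus Q_{R-5s}$.

Fix a reference curve $f_0\in\M(X)$. Choose a smooth $\beta:\mathbb R/4R\mathbb Z\to\mathbb R$ with $\beta(x)=x$ on $[-R-1,R+1]$, with $|\beta'|\le2$, and with higher derivatives bounded independently of $R$. Put $F(x+iy)=f_0(\beta(x)+i\beta(y))$. Then $F:\Sigma\to X$ has bounded derivatives and equals $f_0$ on $Q_{R+1}$.

We choose further data in the following order.
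\begin{itemize}
\item A number $L\ge3$, given by Lemma \ref{apriori}.
\item The radius $r=\min(\frac14,\frac{r_0}{8L})$ and the discs $B_\lambda=D(\lambda,r)$.
\item A finite-dimensional space $W$ of smooth $(0,1)$-forms with compact support in $D_r$, given by Lemma \ref{charts}.
\item A small number $\eta>0$, given by Lemma \ref{apriori}.
\end{itemize}

Consider pairs $\gamma=(g,w)$, where $g:\Sigma\to X$ is smooth and $w=(w_\lambda)_{\lambda\in\Lambda}$. Here $w_\lambda\in W\otimes T_{F(\lambda)}X$, translated to $B_\lambda$. Put $\|w\|=\max_\lambda\|w_\lambda\|_{C^2}$ and
\[
\dist(\gamma,\gamma')=\sup_\Sigma d_X(g,g')+\|w-w'\| .
\]
Let $\A$ be the set of pairs with $|dg|<2L$, $\|w\|<1$ and $d_X(g,F)<r_0/2$ on $\overline O\cup\Lambda$, that satisfy
\begin{equation}\label{eq}
\db g=P_{F,g}(\db F)+\sum_\lambda P_{F(\lambda),g}(w_\lambda).
\end{equation}
The right side is defined, because $\db F$ is supported in $O$ and $g(B_\lambda)$ lies within $3r_0/4$ of $F(\lambda)$. Note that $(F,0)\in\A$, and that on $Q$ the map $g$ is holomorphic off the supports of the $w_\lambda$. Call a pair \emph{inner} if $|dg|\le L$, $\|w\|\le\frac12$ and $d_X(g,F)\le r_0/4$ on $\overline O\cup\Lambda$.

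This is Kuranishi's device of adding obstruction parameters. Since they are added only where $g$ stays in a fixed chart, we obtain one global complex manifold.

\begin{lemma}\label{charts}
For a suitable $W$, the set $\A$ is a complex manifold whose components have dimension at most $CR^2$. On it, $w$ and the values $g(z)$ are holomorphic. Moreover:
\begin{enumerate}
\item Every inner $\gamma\in\A$ has a holomorphic chart, defined on the unit ball $B$ of a normed space, in which the image of $B/2$ contains all $\gamma'\in\A$ with $\dist(\gamma,\gamma')\le c$.
\item Let $(g,0)$ be inner, with $g$ bounded in $C^2$ by a constant depending only on $X$. If it satisfies \eqref{eq} up to an error of $C^1$-norm $\tau\le c$, then some element of $\A$ lies within $C\tau$ of it, in $\dist$ and in $C^1$.
\item There is a finite set $\Xi\subset D_r$ such that any $\gamma,\gamma'\in\A$ with $\dist(\gamma,\gamma')\le c$ satisfy
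\[
\dist(\gamma,\gamma')\le C\Bigl(\max_{z\in\Lambda+\Xi}d_X(g(z),g'(z))+\|w-w'\|\Bigr).
\]
\end{enumerate}
The choices of $W$ and $\Xi$ do not depend on $R$ or $f_0$.
\end{lemma}

\begin{proof}
Let $(g,w)$ be in $\A$, or as in (2). By elliptic regularity $g$ is bounded in $C^2$ independently of $W$, because $\|w\|$ is a $C^2$-norm. Write a nearby pair as $(\Exp_gv,w+w')$, and give $x=(v,w')$ the norm $\sup|v|+\|w'\|$. Since $\Exp$ is holomorphic in $v$, equation \eqref{eq} becomes
\begin{equation}\label{lin}
\overline Dv-Pw'+\mathcal N(x)=\alpha_0 .
\end{equation}
Here $\overline D$ is a complex-linear Cauchy--Riemann operator on $g^*TX$, and $Pw'=\sum P_{F(\lambda),g}w'_\lambda$. The term $\alpha_0$ comes from the error of $(g,w)$. The term $\mathcal N(x)$ contains no derivatives of $x$; it is pointwise holomorphic in $x$, uniformly bounded, and vanishes to second order.

The restrictions of the operators $\overline D$ to the discs $D(\lambda,4s)$ form a precompact family with H\"older coefficients. Holomorphic bundles on a disc are trivial, and a holomorphic frame persists under small perturbations. So on $D(\lambda,3s)$ there are $\overline D$-holomorphic frames that are bounded in $C^{1/2}$, together with their inverses, independently of $W$.

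\smallskip
\emph{A right inverse.} Let $\alpha$ be a bounded $g^*TX$-valued $(0,1)$-form, and let $\alpha_\lambda$ be its restriction to the grid square of $\lambda$. Work in the above frame, with $\zeta=z-\lambda$. The Cauchy transform $\mathcal C\alpha_\lambda$ equals $\sum_{j\ge1}a_j\zeta^{-j}$ for $|\zeta|>s$. Fix cutoff functions $\beta_0$ and $\beta_1$, where $\beta_0$ is supported in $B_\lambda$ and equals $1$ near $\lambda$, and $\beta_1$ is supported in $|\zeta|<3s$ and equals $1$ for $|\zeta|\le2s$. Then
\[
v_\lambda=\beta_1\Bigl(\mathcal C\alpha_\lambda-(1-\beta_0)\sum_{j\le J}a_j\zeta^{-j}\Bigr)
\]
satisfies
\[
\overline Dv_\lambda=\alpha_\lambda+\db\beta_0\sum_{j\le J}a_j\zeta^{-j}+O(2^{-J}\|\alpha\|_\infty).
\]
The middle term is supported in a fixed compact subset of $B_\lambda$, and has $C^{1/2}$-norm at most $C_J\|\alpha\|_\infty$. Bounded sets of $C^{1/2}$ are precompact in $C^0$. So, for $W$ large enough in terms of $J$, this term equals $Pw'_\lambda+O(2^{-J}\|\alpha\|_\infty)$, where $w'_\lambda$ is a bounded linear function of $\alpha$.

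The discs $D(\lambda,3s)$ have bounded overlap. Choose $J$ large and sum over $\lambda$. This solves $\overline Dv-Pw'=\alpha$ up to an error of at most $\frac12\|\alpha\|_\infty$. A Neumann series then gives a right inverse $\mathcal R$ of $x\mapsto\overline Dv-Pw'$, of norm at most $C$ for the supremum norms. By Riemann--Roch, the kernel of this operator has dimension $\deg g^*TX+n|\Lambda|\dim W\le CR^2$.

The map $x\mapsto x+\mathcal R\mathcal N(x)$ is biholomorphic on a ball of uniform radius. It carries the solutions of \eqref{lin} onto an open part of the translate of the kernel by $\mathcal R\alpha_0$. Interior Schauder estimates bound the derivatives of a solution $v$ in terms of $\|x\|$ and $\alpha_0$. This proves the first assertions, (1) and (2).

\smallskip
\emph{Proof of} (3). In the holomorphic frame, subtract from $v$ the Cauchy transform of $\overline Dv$. Apply Lagrange interpolation, at sufficiently many points $\Xi\subset D_r$, to the holomorphic function that remains. This gives
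\[
\sup_{D(\lambda,s)}|v|\le\tfrac14\sup_{D(\lambda,3s)}|v|+C\Bigl(\max_{\lambda+\Xi}|v|+\sup_{D(\lambda,3s)}|\overline Dv|\Bigr).
\]
By \eqref{lin} with $\alpha_0=0$, we have $\sup|\overline Dv|\le C\|w'\|+C\|x\|\sup|v|$. Take the maximum over $\lambda$, and absorb the terms in $\sup|v|$ when $\|x\|$ is small.
\end{proof}

Now that $W$ is fixed, the elements of $\A$ are uniformly bounded in every $C^j$. For nearby elements, $\dist$ bounds every $C^j$-distance up to a constant.

\subsection{Potentials and an a priori estimate}\

For $\gamma\in\A$, define a $2$-form $\mu_g$ on $Q$ by $\mu_g=dd^c(\varphi_{F(\lambda)}\circ g)$ on each $B_\lambda$, and $\mu_g=g^*\omega$ elsewhere. The two expressions agree where $g$ is holomorphic, and $|\mu_g-g^*\omega|\le C\|w\|\,dxdy$. Let $U_g$ solve
\[
dd^cU_g=\mu_g\ \text{ in }Q,\qquad U_g(z)=\varphi_{F(z)}(g(z))\ \text{ on }\partial Q .
\]
For $\lambda\in\Lambda\cap Q$ put
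\[
H_\lambda(\gamma)=U_g(\lambda)-\varphi_{F(\lambda)}(g(\lambda)).
\]
The Green function of $Q$ has integral $O(R^2)$. Therefore
\begin{equation}\label{Hbound}
|H_\lambda|\le CR^2,\qquad|H_\lambda(\gamma)-H_\lambda(\gamma')|\le CR^2\dist(\gamma,\gamma')\quad\text{if }\dist(\gamma,\gamma')\le c .
\end{equation}
The next lemma is where the K\"ahler condition is essential.

\begin{lemma}\label{ph}
Each $H_\lambda$ is pluriharmonic on $\A$.
\end{lemma}

\begin{proof}
Work near one point of $\A$. Cover $Q$ by relatively open sets $O_i$ that all nearby $g$ map into the domains of K\"ahler potentials $\psi_i$. Include the discs $B_\lambda$, with the potentials $\varphi_{F(\lambda)}$. Let the other $O_i$ avoid $\Lambda$ and the supports of the translated forms in $W$. Then $\mu_g=dd^c(\psi_i\circ g)$ on $O_i$.

Take a subordinate partition of unity $\theta_i$ and put $V_g=\sum\theta_i\,\psi_i\circ g$. Then
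\[
dd^c(U_g-V_g)=dd^c\sum_i\theta_i\,(\psi_j-\psi_i)\circ g\ \text{ on }O_j,\qquad
U_g-V_g=\sum_i\theta_i\,(\varphi_F-\psi_i)(g)\ \text{ on }\partial Q .
\]
Differences of K\"ahler potentials are pluriharmonic, and $g(z)$ is holomorphic in $\gamma$. So both right sides are pluriharmonic in $\gamma$ at every $z$. The Dirichlet problem is linear, so the same holds for $U_g-V_g$. Its value at $\lambda$ is $H_\lambda$.
\end{proof}

Define on $\A$, using the supremum norm on $\overline O$,
\begin{align*}
\Psi(\gamma)&=\eta^{-1}\bigl(w,\ (\Log_Fg)|_{\overline O}\bigr),\\
p(\gamma)&=\max_{\lambda\in\Lambda\cap Q}\max\Bigl\{\log\frac{8\|\Log_{F(\lambda)}g(\lambda)\|}{r_0},\ \ |H_\lambda(\gamma)-H_\lambda(F,0)|-1\Bigr\}.
\end{align*}
Locally each $H_\lambda$ is the real part of a holomorphic function. So $p$ is locally a psh function of
\[
k=(n+1)(2R/s)^2
\]
holomorphic functions.

\begin{lemma}\label{apriori}
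There is $L=L(X,s)$ such that, for small $\eta$, every $\gamma\in\A$ with $\|\Psi(\gamma)\|\le1$ and $p(\gamma)\le0$ is inner.
\end{lemma}

\begin{proof}
Only the bound on $|dg|$ needs proof. Whatever $L$, $r$ and $W$ are, the following hold once $\eta$ is small in terms of them, uniformly in $R$ and $f_0$.
\begin{enumerate}
\item[(i)] On $Q$ we have $\mu_g\ge-dxdy$ and $|\mu_g-g^*\omega|\le dxdy$.
\item[(ii)] Outside $Q_{R-4s}$ we have $|dg|\le|dF|+1\le3$.
\item[(iii)] Let $E$ be one of the numbers $E_1,E_2$ defined below. If $D(z,1)\subset Q$ and $\int_{D(z,1)}g^*\omega\le E$, then $|dg|(z)\le L(E)+1$.
\end{enumerate}
Here (ii) follows from interior estimates on $O$. For (iii), let $\eta\to0$. The maps then subconverge in $C^1$ to holomorphic ones, and \eqref{nobubble} applies.

We use only (i)--(iii) from now on, so the constants $C',K_1,E_1,E_2$ below are independent of $L$, $r$ and $W$. Let $V=U_g-U_F$. Then $|V|\le C'$ on $\partial Q$ and on $\Lambda\cap Q$. The measure $dd^cV+2\,dxdy$ is positive and dominates $g^*\omega$. Let $V$ attain its maximum at $z_0$.

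Suppose first that $z_0$ is within $4s$ of $\partial Q$. Since $Q$ is convex, the harmonic measure of $\partial Q$ in $Q\cap D(z_0,8s)$, seen from $z_0$, is bounded below. Apply the two-constants theorem to the subharmonic function $V+\pi|z-z_0|^2$. It gives $V(z_0)\le C'$.

Suppose next that $D(z_0,4s)\subset Q$. Since $z_0$ is a maximum point, Jensen's formula bounds the mass of $dd^cV+2\,dxdy$ in $D(z_0,3s)$ by a number $E_1=E_1(s)$. By (iii) and (i), $|dd^cV|\le C'dxdy$ on $D(z_0,2s)$. The function $V(z_0)-V$ is nonnegative there and vanishes at $z_0$. By Harnack's inequality it is at most $C'$ on $D(z_0,s)$. This disc contains a marked point, so again $V(z_0)\le C'$.

Thus $V\le K_1$ on $Q$, while $V\ge-C'$ at the marked points. Apply Jensen's formula on each disc $D(\lambda,3s)\subset Q$. It bounds the mass in $D(\lambda,2s)$ by a number $E_2=E_2(X,s)$. By (iii), $|dg|\le L(E_2)+1$ on $Q_{R-3s}$. In view of (ii), we may take $L=\max(3,L(E_2)+1)$.
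\end{proof}

\subsection{End of the proof}\

\begin{proof}[Proof of Theorem \ref{kahler}]
The implication (2)$\Rightarrow$(3) is in (C1). To prove (3)$\Rightarrow$(1), we continue to assume that $X$ has no rational curve.

Let $\varepsilon$ be small, and let $R$ be the least multiple of $s$ exceeding $\varepsilon^{-5}$. Let $M=C_*\varepsilon^{-2}$, where $C_*=C_*(X,s)$ is large, and put $\tau=\e^{-2M}$.

\smallskip
\emph{Step 1: localization.} Partition $\M(X)$ so that any two curves in one class satisfy the following.
\begin{itemize}
\item They are within a small constant $c'=c'(X,s)$ of each other on $Q$.
\item They are within $\tau$ of each other on $Q_{R+1}\setminus Q_{R-6s}$.
\item The Green potentials in $Q$ of their forms $f^*\omega$ differ by at most $\frac18$ at each marked point.
\end{itemize}
By (C2), the number of classes is at most $\exp(CR^2+CRM^2)(CR^2)^k$. Since $RM^2\le C\varepsilon^{-9}$, this is at most $\e^{CR^2}R^{2k}$.

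Fix a class, and use one of its members as $f_0$. For $f$ in the class, let $\tilde f=\Exp_F(\beta_2\Log_Ff)$, where the cutoff $\beta_2$ equals $1$ on $Q_{R-2}$ and $0$ outside $Q_{R-1}$. By Cauchy's estimates, $(\tilde f,0)$ satisfies \eqref{eq} up to an error $C\tau$ in $C^1$. Lemma \ref{charts}(2) gives $\gamma_f\in\A$ whose map is $C\tau$-close in $C^1$ to $f$ on $Q$. Moreover
\[
\|\Psi(\gamma_f)\|\le C\tau\le\e^{-M},\qquad|H_\lambda(\gamma_f)-H_\lambda(F,0)|\le\tfrac18+Cc'+CR^2\tau .
\]
For small $c'$, therefore, $p(\gamma_f)\le-\frac12$. Also, any two of the $\gamma_f$ are close enough for Lemma \ref{charts}(3) to apply.

\smallskip
\emph{Step 2: counting in one class.} Let $Y=\{\gamma\in\A:\|\Psi\|<1,\ p<0\}$. By Lemma \ref{apriori} and the $C^j$ bounds, $Y$ is relatively compact in $\A$. So the sublevel sets in Proposition \ref{key} are compact. Put
\[
\Theta(\gamma)=\bigl(\Log_{F(\lambda)}g(\lambda+\xi)\bigr)_{\lambda\in\Lambda,\ \xi\in\Xi}\in\C^\nu,\qquad\Phi=R^3(\Theta,\Psi).
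\]
Here $\nu\le CR^2$. We use the root-mean-square norm for $\Theta$ and the maximum norm for $\Phi$. Then $K\le C$ and $K'\le CR^3$, so $M$ is admissible when $C_*$ is large.

By Lemma \ref{charts}(3), $\Phi$ is locally injective. Hence the compact analytic subsets of $Y$ are finite. The same lemma shows that a point of $\{\|\Phi-\Phi(\gamma_f)\|\le1\}$ within $c$ of $\gamma_f$ is within $CR^{-3}$ of it. By connectedness, the whole component of $\gamma_f$ in this set is within $CR^{-3}$ of $\gamma_f$. Now \eqref{Hbound} gives condition (c) at $\gamma_f$.

The maps in $Y$ are $L$-Lipschitz, and each $w_\lambda$ lies in a ball of bounded dimension. So $Y$ has a $c$-net of at most $\e^{CR^2}$ points. By Lemma \ref{charts}(1), it is covered by that many half-charts. On the full charts, $u_1$ has oscillation at most $C$, and $u_2$ has oscillation at most $CR^2$. By Lemma \ref{cln}, each integral in \eqref{count} is at most $\e^{CR^2}R^{2k}$.

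Apply Proposition \ref{key} to the part of $Y$ of each dimension $m\le CR^2$. It shows that the points $\Theta(\gamma_f)$ are covered by $\e^{CR^2}(MR^2)^k$ balls of radius $\varepsilon$. By (C3), the same holds for the maximum norm, with a larger $C$. If two such points lie in one ball, Lemma \ref{charts}(3) shows that the corresponding curves are within $C\varepsilon$ on $Q$.

\smallskip
\emph{Step 3: conclusion.} Summing over the classes gives
\[
\log\#(\M(X),Q,C\varepsilon)\le CR^2+k\log(MR^4)\le CR^2+22\,k\log\tfrac1\varepsilon .
\]
By (C1), $h_{\rm top}(C\varepsilon)\le C+22(n+1)s^{-2}\log\frac1\varepsilon$. Hence $\umdim(\M(X))\le22(n+1)/s^2$. Since $s$ is arbitrary, $\umdim(\M(X))=0$.

\smallskip
The implication (1)$\Rightarrow$(2) is the elementary direction; we include it for completeness. Let $\phi:\PP^1\to X$ be nonconstant, and parametrize it so that it is an immersion at $\infty$. As in \cite[Example 2.1]{T24}, the functions
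\[
h_t(z)=\sum_{\lambda\in\mathbb Z[i]}\frac{t_\lambda}{(z-\lambda)^3},\qquad t\in[1,2]^{\mathbb Z[i]},
\]
are uniformly Lipschitz maps to $\PP^1$. Thus $\phi(h_t(cz))\in\M(X)$ for a small $c>0$. Since $\phi$ is injective near $\infty$, this curve determines $h_t$ near its poles, and hence determines $t$. So the full shift $[1,2]^{\mathbb Z^2}$ embeds in the action of $c^{-1}\mathbb Z[i]$ on $\M(X)$. It follows that $\mdim(\M(X))\ge c^2>0$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{proj}

Now $X\subset\PP^N$ may contain rational curves. After enlarging $N$ we may assume $N>n$. A \emph{lift} of $f$ is a holomorphic map $F$ into $\widehat X\setminus\{0\}$ with $[F]=f$. It satisfies $dd^c\log\|F\|=f^*\omega$.

Fix a continuous function $b:X\to[0,1]$ with $b\ge1/a$, and fix $\delta\in(0,1)$. In this section, constants depend only on $X$, $b$ and $\delta$. We shall prove the following.

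\begin{prop}\label{weighted}
For $\varepsilon\in(0,\frac12)$, all $R\ge R(\varepsilon)$ and all $t\ge0$, the set
\[
\mathcal K=\Bigl\{f\in\M(X):\int_{D_R}b(f)\,f^*\omega\le t\Bigr\}
\]
satisfies $\#(\mathcal K,D_{R-4},\varepsilon)\le\e^{CR^2}\varepsilon^{-2(n+1)(t+20\delta R^2)}$.
\end{prop}

\subsection{Marked points and sampling}\

Choose $\kappa>0$ so that $b$ varies by at most $\delta$ between points at distance at most $2\kappa$. Tile $\C$ by half-open squares $\square$ of area $1/\delta$. Given $f_0\in\M(X)$, let $z_\square$ minimize $b\circ f_0$ on the closure of $\square$, and put
\[
b_\square=b(f_0(z_\square))+\delta,\qquad E_\square=\int_\square f_0^*\omega,\qquad N_\square=\lceil b_\square(E_\square+1)\rceil .
\]
Mark $N_\square$ points of $\square\cap D(z_\square,\kappa)$, taken from a fixed, sufficiently fine lattice. For a marked point $\lambda\in\square$ we then have
\begin{equation}\label{mark}
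d_X(x,f_0(\lambda))\le\kappa\quad\Longrightarrow\quad1/a(x)\le b(x)\le b_\square .
\end{equation}
Also $N_\square\le\int_\square b(f_0)f_0^*\omega+4$. So if $f_0\in\mathcal K$ and $R$ is large, then $D_R$ contains at most $t+20\delta R^2$ marked points. In any case it contains at most $CR^2$.

\begin{lemma}\label{sampling}
There are $T,K_1\ge1$ with the following property. Let $F_0$ be a lift of $f_0\in\M(X)$, and let $G:\overline{D(z_0,T)}\to\widehat X\setminus\{0\}$ be holomorphic. Suppose that $\|G\|\le\|F_0\|$, with equality at $z_0$. Suppose also that $d_X([G(\lambda)],f_0(\lambda))\le\kappa$ at all marked points of the disc. Then $\|G(\lambda)\|\ge\|F_0(\lambda)\|/K_1$ at one of these points.
\end{lemma}

\begin{proof}
Let $l(z)=\log^+(T/|z-z_0|)$, let $l_\square=\inf_\square l$, and let $I(f_0)=\int l\,f_0^*\omega$. The measure $f_0^*\omega+\delta\,dxdy$ has bounded density and gives $\square$ the mass $E_\square+1$. Hence, if $T$ is a large constant,
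\begin{equation}\label{jensen}
\sum_\square l_\square(E_\square+1)\ge I(f_0)+\frac{\delta\pi T^2}2-CT\ge I(f_0)+1 .
\end{equation}

Suppose that the conclusion fails for $K_1=j$, with data $f_j,F_j,G_j$, for every $j$. Translate the centres to $0$. Multiply $F_j$ and $G_j$ by a common unit so that $\|F_j\|=1$ on $|z|=T$. Then $\|G_j\|\le1$ and $\log\|G_j(0)\|=-I(f_j)$. Pass to a subsequence along which the squares, the marked points, and the numbers $E_\square,b_\square,I(f_j)$ all converge. We may also assume that $G_j\to G$ locally uniformly, and that the values of $[G_j]$ at the marked points converge.

We have $G(0)\ne0$, while $G$ vanishes at the limit marked points in $D_T$. These points are distinct. By Lemma \ref{bubble} and \eqref{mark}, those coming from $\square$ are zeros of order at least $1/b_\square$. Together they contribute at least $E_\square+1$ zeros. Jensen's formula now gives
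\[
\sum_\square l_\square(E_\square+1)\le-\log\|G(0)\|=\lim I(f_j)
\]
for the limit data. This contradicts \eqref{jensen}.
\end{proof}

For $x\in\widehat X\setminus\{0\}$, let $\pi_x$ be the orthogonal projection onto the tangent space $T_x\widehat X$, which has dimension $n+1$. Fix $\eta\in(0,\frac14)$ such that all $y\in\widehat X$ with $\|y-x\|\le3\eta\|x\|$ satisfy
\begin{equation}\label{sheet}
\|y-x\|\le\tfrac32\|\pi_x(y-x)\|,\qquad d_X([x],[y])\le\kappa .
\end{equation}

\subsection{Proof of Proposition \ref{weighted}}\

Throughout, $R$ is large in terms of $\varepsilon$. Let $\mathbb T$ be the circle $|z|=R$, and let $\mathbb A$ be the annulus $R-T-1\le|z|\le R$.

\smallskip
\emph{Step 1: localization.} For $f\in\M(X)$ put
\[
\phi_f(z)=\int_{D_{7R}}\log\frac{|z-\zeta|}R\,f^*\omega(\zeta),
\]
and choose a lift $F$ on $D_{7R}$ with $\|F\|=\e^{\phi_f}$. Then $|\phi_f|\le C_2R^2$ on $\overline D_{6R}$, for a constant $C_2\ge1$. The third derivatives of $\phi_f$ are bounded on $D_{3R}$. Indeed, the density $|df|^2$ has bounded derivatives, and $|z|^{-3}$ is integrable at infinity.

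Partition $\mathcal K$ according to the integer parts of $\phi_f$ at the Gaussian integers in $[-2R,2R]^2$. Third differences along each row are bounded, so there are at most $\e^{CR^2}$ classes. Within a class, the functions $\phi_f$ differ by at most $C$ on $D_{R+3}$.

On any disc of radius $2$, the weight $\e^{\phi_f}$ is comparable to the modulus of a holomorphic function. So (C2) applies to norms with this weight. Subdividing, we obtain at most $\exp(CR^2+CR\log^2R)\le\e^{CR^2}$ classes, each with a reference member $f_0$, in which
\begin{equation}\label{class}
\|F-F_0\|\le\frac{\eta\,\|F_0\|}{4\sqrt{n+1}}\ \text{ on }\overline D_R,\qquad\|F-F_0\|\le R^{-5}\|F_0\|\ \text{ on }\mathbb A .
\end{equation}
Fix one class, and use the marked points of $f_0$ in $D_R$.

\smallskip
\emph{Step 2: equations.} Choose finitely many forms of one degree $d$ that generate the ideal sheaf of $X$. Let $q=(q_1,\dots,q_{N-n})$ consist of linear combinations of them, and let $\iota:\C^{N-n}\to\C^{N+1}$ be linear. Put $J=\det(dq\circ\iota)$, a form of degree $d'=(N-n)(d-1)$. We claim that $q$ and $\iota$ can be chosen, with all coefficients in the unit disc, so that
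\begin{equation}\label{J}
|J(F_0)|\ge R^{-3}\|F_0\|^{d'}\quad\text{on }\mathbb T .
\end{equation}

Choose the coefficients independently and uniformly. For a unit vector $x\in\widehat X$, the number $J(x)$ is a multi-affine polynomial in these coefficients. Its largest coefficient is bounded below, because $X$ is smooth. For $\xi$ uniform in the unit disc,
\[
\mathbb E|u+v\xi|^{-3/2}\le C\max(|u|,|v|)^{-3/2}.
\]
By induction on the variables, $\mathbb E|J(x)|^{-3/2}\le C$. So $|J(x)|\le2R^{-3}$ has probability at most $CR^{-9/2}$. Since $f_0$ is Lipschitz, it suffices to exclude this event at $CR^4$ points of $\mathbb T$. This proves the claim.

By \eqref{J} and Jensen's formula, $J(F_0)$ has $m_0\le CR^2$ zeros in $D_R$.

\smallskip
\emph{Step 3: an algebraic model.} Let $D=\lceil C_3R^2\rceil\ge2m_0$, where $C_3$ is large. Consider the tuples $(G,\sigma,\alpha,\beta)$ of polynomials such that
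\[
J(G)=\sigma\alpha,\qquad q(G)=\sigma^2\beta .
\]
Here $G$ is $\C^{N+1}$-valued of degree at most $D$, $\sigma$ is monic of degree $m_0$, $\deg\alpha\le d'D$ and $\deg\beta\le dD$. They form an algebraic set $\mathcal V$, defined by $O(R^2)$ equations of bounded degree in $O(R^2)$ variables. By B\'ezout's inequality \cite[Example 12.3.1]{F}, the degrees of its irreducible components sum to at most $\e^{CR^2}$.

Define, with supremum norms,
\[
\Psi=\Bigl(R^4\,\frac{G-F_0}{\|F_0\|}\Big|_{\mathbb A},\ \ \e^{3C_2R^2}\frac{q(G)}{\|F_0\|^d}\Big|_{\mathbb T}\Bigr).
\]
Let $\ell\in\C^k$ list the coordinates, in orthonormal bases, of the vectors
\[
\frac{\sqrt{n+1}}{\eta\|F_0(\lambda)\|}\,\pi_{F_0(\lambda)}\bigl(G(\lambda)-F_0(\lambda)\bigr)
\]
over all marked points. Thus $k\le(n+1)(t+20\delta R^2)$ and $k\le CR^2$. Put $p=\log\|\ell\|_\infty$ and $\mathcal U=\{\|\Psi\|<1,\ p<0\}$. On $\mathcal U$ we have $|J(G)|\ge\frac12R^{-3}\|F_0\|^{d'}$ on $\mathbb T$. By Rouch\'e's theorem, $J(G)$ has exactly $m_0$ zeros in $D_R$. The same is true of $J(F)$ for every $F$ in the class.

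Given such an $F$, let $\sigma$ be the monic polynomial with these zeros. Let $G$ be the Hermite interpolant of $F$ at the zeros of $\sigma^2z^{D+1-2m_0}$. Hermite's integral formula on $|z|=5R$ gives, on $\overline D_R$,
\begin{equation}\label{hermite}
\|G-F\|\le2^{-D}\e^{C_2R^2}\le\e^{-5C_2R^2}\|F_0\| .
\end{equation}
Since $G\equiv F$ modulo $\sigma^2$, we obtain a point $y_f\in\mathcal V$. By \eqref{class} and \eqref{hermite}, it satisfies $\|\Psi(y_f)\|\le2/R$ and $p(y_f)\le-1$.

\smallskip
\emph{Step 4: boundedness.} Let $V$ be an irreducible component of $\mathcal V$. Let $Z$ be an irreducible component of the analytic set $V\cap\mathcal U$ that contains some $y_f$. We claim that on $Z$
\begin{equation}\label{bdd}
\|G\|\le3K_1\|F_0\|\quad\text{throughout }\overline D_R .
\end{equation}

The roots of $\sigma$ never lie on $\mathbb T$, and $Z$ is connected. So they all lie in $D_R$, and $\alpha$ has no zero in $\overline D_R$. Hence $q(G)/J(G)^2=\beta/\alpha^2$ is holomorphic on $\overline D_R$.

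We correct $G$ to an exact solution by Tougeron's form of Newton's method \cite{To}. With $B=\iota\circ\operatorname{adj}(dq\circ\iota)$, Taylor's formula reads
\[
q\bigl(x+J(x)B(x)v\bigr)=q(x)+J(x)^2\bigl(v+P(x,v)\bigr),
\]
where $P$ is a polynomial of order at least two in $v$, with bounded coefficients. For $\|x\|<3$ and $\|y\|<c$, the equation $v+P(x,v)=-y$ has a holomorphic solution $v(x,y)$ with $\|v\|\le2\|y\|$.

Let $u$ be holomorphic and nowhere zero on $\overline D_R$, with $|u|\,\|F_0\|=1$ on $\mathbb T$. Put $x=uG$ and $y=q(x)/J(x)^2$. By the maximum principle, on $\overline D_R$,
\[
\|x\|\le2,\qquad\|y\|\le4R^6\e^{-3C_2R^2},\qquad|u|^{-1}\le\e^{C_2R^2}.
\]
Therefore
\[
G^\sharp=u^{-1}\bigl(x+J(x)B(x)v(x,y)\bigr)
\]
is holomorphic on $Z\times\overline D_R$. It satisfies $q(G^\sharp)=0$ and $\|G^\sharp-G\|\le R^{-5}\|F_0\|$.

For $z\in\mathbb T$, the point $G^\sharp(z)$ lies in the $(n+1)$-dimensional manifold $\{q=0,\ J\ne0\}\setminus\{0\}$. The points of $\widehat X$ form an open and closed subset of this manifold. At $y_f$, apply the formula for $G^\sharp(z)$ along the segment from $F(z)$ to $G(z)$. At $F(z)$ it returns $F(z)\in\widehat X$. By connectedness, $G^\sharp(z)\in\widehat X$ at $y_f$, and then on all of $Z$. So $G^\sharp$ maps $\mathbb T$, and hence $\overline D_R$, into $\widehat X$.

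At a marked point, $p<0$ and \eqref{sheet} show that the ratio $\|G^\sharp(\lambda)-F_0(\lambda)\|/\|F_0(\lambda)\|$ never lies in $[2\eta,3\eta]$. It is below $2\eta$ at $y_f$, hence on all of $Z$. Thus $d_X([G^\sharp(\lambda)],f_0(\lambda))\le\kappa$. Moreover $\|G^\sharp\|\le2\|F_0\|$ at the marked points and on $\mathbb A$.

The points of $Z$ at which $G^\sharp$ has a zero form an analytic subset, by Remmert's proper mapping theorem. This subset omits $y_f$, so it is nowhere dense in the irreducible space $Z$. Take a point outside it, and let $m_*=\max\|G^\sharp\|/\|F_0\|$. If $m_*>2$, the maximum is attained at a point $z_0$ with $\overline{D(z_0,T)}\subset D_R$. Lemma \ref{sampling}, applied to $G^\sharp/m_*$, then gives $m_*\le2K_1$. By density and continuity, \eqref{bdd} follows.

\smallskip
\emph{Step 5: counting.} Let $Y$ be the union of all such $Z$ in a given $V$. It is closed in $\mathcal U$. It is also bounded, because \eqref{bdd} and the location of the roots of $\sigma$ bound all the coordinates. Apply Proposition \ref{key} with $\Phi=10\,\ell$ and $\Theta=G$, where
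\[
\|G\|_2^2=\frac1{\pi R^2}\int_{D_R}\frac{\|G\|^2}{\|F_0\|^2}\,dxdy .
\]
We may take $K=3K_1$, $K'=10$ and $M=C\varepsilon^{-2}$. Conditions (b) and (c) hold at the points $y_f$ when $R$ is large. The map $\Psi$ is polynomial of degree at most $d$, and $\ell$ is affine. So by (M4), the integrals in \eqref{count} are at most $d^{\dim V}\deg V$. Sum over $V$ and use \eqref{hermite}. The lifts in our class are then covered by $\e^{CR^2}\varepsilon^{-2k}$ sets of $\|\cdot\|_2$-diameter at most $C\varepsilon$.

It remains to pass to the supremum norm. Fix $F'$ in one such set. For $F$ in the set and each Gaussian integer $z_j\in D_{R-3}$, put
\[
t_j=\Bigl\lceil\varepsilon^{-1}\sup_{D(z_j,2)}\frac{\|F-F'\|}{\|F_0\|}\Bigr\rceil .
\]
The mean value inequality gives $\sum t_j^2\le CR^2$. So there are at most $\e^{CR^2}$ possible sequences $(t_j)$. For each of them, (C2) gives a cover by $\prod_j\exp(C\log^2(2+t_j))\le\e^{CR^2}$ sets on which $f$ varies by at most $C\varepsilon$ over $D_{R-4}$. Sum over the classes and rescale $\varepsilon$. This proves Proposition \ref{weighted}.\qed

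\subsection{Conclusion}\

\begin{proof}[Proof of Theorem \ref{sharp}]
For \eqref{s1}, apply Proposition \ref{weighted} with the constant function $b=1/a(X)$ and the largest possible value of $t$. Let $R\to\infty$, then $\varepsilon\to0$, and then $\delta\to0$.

For \eqref{s2}, put $I_b=\int b(f(0))\,|df|^2(0)\,d\mu$. Partition $\M(X)$ by the integer part of $\int_{D_R}b(f)f^*\omega$, and refine by the covers of Proposition \ref{weighted}. By invariance of $\mu$, the resulting partition has entropy at most
\[
CR^2+2(n+1)\bigl(\pi R^2I_b+1+20\delta R^2\bigr)\log\tfrac1\varepsilon .
\]
Fill a square, up to an arbitrarily small proportion of its area, with finitely many disjoint discs. Then dilate the configuration. Use translates of the above partitions on the discs, and (C2) on the remainder. By (C4),
\[
R(\mu,2\varepsilon)\le C+2(n+1)(I_b+7\delta)\log\tfrac1\varepsilon .
\]
Hence $\urdim(\mu)\le2(n+1)I_b$. Since $1/a$ is upper semicontinuous, we may let $b$ decrease to $1/a$.
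\end{proof}

\begin{proof}[Proof of Corollary \ref{degen}]
Let $a_f$ be the least $j$ with $f(\C)\subset Z_j$, or $\infty$ if there is none. For $j<a_f$ the set $f^{-1}(Z_j)$ is discrete, so $a(f(z))=a_f$ for all but countably many $z$. The function $f\mapsto a_f$ is invariant, and so it is almost surely a constant $a_\mu$. By invariance and Fubini's theorem, \eqref{s2} becomes
\[
\urdim(\mu)\le\frac{2(n+1)}{a_\mu}\int|df|^2(0)\,d\mu .
\]
This is the stated bound on $a_\mu$. If $X$ is not uniruled, then $Z_{a_\mu}$ is a proper subvariety.
\end{proof}

\end{document}
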